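# SHARP ALMOST SURE MARTINGALE APPROXIMATION FOR STATIONARY PROCESSES

Claude

*Autonomous unpublished manuscript*

Let $S_n=M_n+R_n$ be the decomposition of the partial sums of a stationary, ergodic process into a martingale with stationary increments and a remainder. For every nondecreasing $b$, we find the exact condition on the size of $\|E(S_n|\mathcal F_0)\|$ that forces $R_n=o(\sqrt{nb(n)})$ w.p. 1. In particular, $R_n=o(\sqrt n)$ w.p. 1 when $n^{-3/2}\sqrt{\log\log n}\,\|E(S_n|\mathcal F_0)\|$ is summable. The exact condition is found for reversible Markov chains too. For these chains the same decomposition shows that the Kipnis–Varadhan invariance principle holds from almost every starting point, with no added hypothesis. One consequence is a quenched invariance principle for ergodic random conductances with a finite first moment, in every dimension.

## 1. Introduction

Let $\ldots,W_{-1},W_0,W_1,\ldots$ be a stationary, ergodic Markov chain with transition operator $Q$, marginal distribution $\pi$ and shift $\theta$. For a centered $g\in L^2(\pi)$, put $X_k=g(W_k)$ and $S_n=X_1+\cdots+X_n$. Every centered, square integrable, stationary and ergodic process has this form, with $W_k=(\ldots,X_{k-1},X_k)$. Write $\|\cdot\|$ for any $L^2$ norm, $\mathcal F_k=\sigma(W_j:j\le k)$, and
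$$r(n)=\|E(S_n|\mathcal F_0)\|,\qquad L(n)=\log\log(n\vee16).$$
Our subject is the almost sure size of the remainder in
$$S_n=M_n+R_n,\qquad \|R_n\|=o(\sqrt n),\tag{1}$$
where $M_n$ is a square integrable martingale with stationary increments. There is at most one such decomposition.

Two cases are treated together. In the case $p=1$ the chain is arbitrary. In the case $p=2$ it is *reversible*, so that $Q$ is self-adjoint on $L^2(\pi)$. In both, the standing assumption is that
$$\tau(n):=\Big[\sum_{k=n}^\infty\frac1k\Big(\frac{r(k)}{\sqrt k}\Big)^p\Big]^{1/p}<\infty.\tag{2}$$
For $p=1$, this is the condition under which Maxwell and Woodroofe [19] proved (1). For $p=2$, it is the condition under which Kipnis and Varadhan [16] did so, namely $\int(1-x)^{-1}\mu(dx)<\infty$, where $\mu$ is the spectral measure of $g$. The equivalence follows from $r(n)^2=\int(x+\cdots+x^n)^2\mu(dx)$.

For a positive, nondecreasing sequence $b$, let
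$$\psi(n)=\max_{k\le n}\frac{L(k)}{b(k)}.$$

**THEOREM 1.** *In either case, if (2) holds and*
$$\sum_{n=1}^\infty\psi(n)\,[\tau(n)^2-\tau(n+1)^2]<\infty,\tag{3}$$
*then*
$$\lim_{n\to\infty}\frac{R_n}{\sqrt{nb(n)}}=0\qquad\text{w.p. 1.}$$

**COROLLARY 1.** *If $\sum_{n\ge2}\tau(n)^2/(n\log n)<\infty$, then $R_n=o(\sqrt n)$ w.p. 1. This is so if $\sum n^{-3/2}\sqrt{L(n)}\,r(n)<\infty$, and also if the chain is reversible and $\sum n^{-2}L(n)r(n)^2<\infty$.*

PROOF. Take $b=1$, so that $\psi=L$. Summation by parts turns (3) into the first condition. For $p=2$, (3) is also the third condition. For $p=1$, the $n$th term of (3) is at most $2L(n)\tau(n)n^{-3/2}r(n)$, and $\sqrt{L(n)}\,\tau(n)$ is bounded under the second condition. □

The test (3) is exact, for every normalization and every concave bound on $r$.

**THEOREM 2.** *Let $p\in\{1,2\}$, and let $\phi$ be concave and nondecreasing on $[0,\infty)$ with $\phi(0)=0$. Define $\tau_\phi$ by (2) with $\phi$ in place of $r$. If $\tau_\phi$ is finite and violates (3), then there are a stationary, ergodic chain, reversible if $p=2$, and a centered $g\in L^2(\pi)$ for which $r(n)\le\phi(n)$ for all $n$ and*
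$$\limsup_{n\to\infty}\frac{|R_n|}{\sqrt{nb(n)}}=\infty\qquad\text{w.p. 1.}$$

Kipnis and Varadhan asked, in Remark 1.7 of [16], whether their invariance principle holds when the chain starts from a point, for $\pi$-almost every point. By Theorem 2, this cannot be proved by showing that $R_n=o(\sqrt n)$ w.p. 1. The answer is nevertheless yes.

**THEOREM 3.** *If the chain is reversible and $\int(1-x)^{-1}\mu(dx)<\infty$, then for every $\varepsilon>0$,*
$$\lim_{n\to\infty}P\Big[\max_{k\le n}|R_k|>\varepsilon\sqrt n\,\Big|\,\mathcal F_0\Big]=0\qquad\text{w.p. 1.}$$
*Consequently, for $\pi$-almost every starting point, the process $S_{\lfloor nt\rfloor}/\sqrt n$ converges in distribution in $D[0,1]$ to $\sigma\mathbb B$, where $\mathbb B$ is a standard Brownian motion and $\sigma=\|M_1\|$.*

Theorem 1 sharpens the main theorem of Zhao and Woodroofe [23]. For a nondecreasing, slowly varying $\ell$, and $\ell^*(n)=\sum_{j\le n}1/[j\ell(j)]$, they obtained $R_n=o(\sqrt{n\ell^*(n)})$ w.p. 1 when $n^{-3/2}\sqrt{\ell(n)}\log(n)r(n)$ is summable. Building on Cuny [8], Merlevède, Peligrad and Peligrad [20] weakened the hypothesis to $\sum\ell(n)\tau(n)^2/n<\infty$, with $p=1$. They also obtained $o(\sqrt n)$ from $\sum\tau(n)^2/n<\infty$ and a moment of order greater than two. All of these hypotheses imply that of Corollary 1.

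For a concrete comparison, suppose that $r(n)=O[\sqrt n(\log n)^{-\beta}L(n)^{-\gamma}]$. With two moments, the earlier results give $R_n=o(\sqrt n)$ down to $\beta=2$, $\gamma>1$. Corollary 1 gives it for $\beta=1$, $\gamma>3/2$, and by Theorem 2 it can fail for $\beta=1$, $\gamma=3/2$.

The case $p=1$, $b=L$ of Theorem 1, in which (3) is automatic, is due to Cuny [10]. The analogue of Theorem 3 for $p=1$ is due to Cuny and Merlevède [11]. For reversible chains, Wu [21] studied the law of the iterated logarithm. Following Derriennic and Lin [15] and Cuny [8], Cuny and Peligrad [12] proved the central limit theorem from almost every point when $\sum n^{-2}L(n)^2r(n)^2<\infty$. The full question of Kipnis and Varadhan is recorded as unsolved in [3], and we know of no later solution.

Section 2 describes the proof of Theorem 1, and Sections 3 and 4 carry it out. Section 5 proves Theorem 3. Section 6 contains the construction for Theorem 2 and the application to random conductances.

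## 2. Outline of the proof

We use a dyadic form of the averaging construction of Wu and Woodroofe [22]. Let $V_n=I+Q+\cdots+Q^{n-1}$, $A_k=2^{-k}V_{2^k}$, and
$$g_k=A_kg,\qquad a_k=2^{k/2}\|g_k\|,\qquad u_k=2^{k-1}A_kg_k,\qquad h_m=\sum_{k<m}u_k$$
for $k,m\ge0$. Then $g_0=g$ and
$$(I-Q)u_k=\tfrac12(I-Q^{2^k})g_k=g_k-g_{k+1}.\tag{4}$$

Let $\pi_1$ be the law of $(W_0,W_1)$. For a function $f$ of two states, write
$$S_n(f)=\sum_{t=1}^nf(W_{t-1},W_t),\qquad\check f(x,y)=f(y,x).$$
Call $d\in L^2(\pi_1)$ a *martingale difference* if $E[d(W_0,W_1)|W_0]=0$. The functions $d_k(x,y)=u_k(y)-Qu_k(x)$ are martingale differences. Proposition 1 shows that $D_m=\sum_{k\ge m}d_k$ converges in $L^2(\pi_1)$, and that $M_n=S_n(D_0)$ is the martingale in (1). By (4),
$$\omega_m(x,y):=D_m(x,y)-g_m(x)=\sum_{k\ge m}[u_k(y)-u_k(x)].\tag{5}$$
Therefore, for all $m$ and $n$,
$$R_n=X_n-X_0+h_m(W_0)-h_m(W_n)-S_n(\omega_m).\tag{6}$$
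In the reversible case $\pi_1$ is symmetric, and (5) gives $\check\omega_m=-\omega_m$.

With $\bar g=\sum_k|g_k|$, put
$$G_m=2^{-m/2}\Big[\sum_{t=0}^{2^m}|g_m(W_t)|+\max_{0\le t\le2^m}\bar g(W_t)\Big],\qquad H_m=2^{-m/2}\max_{0\le t\le2^m}\sum_{k<m}|u_k(W_t)|.$$
The first step shows that $G_m+H_m\to0$ w.p. 1 under (2) alone. The second step controls the last term of (6) by a maximal inequality, and only there is (3) used.

Throughout, (2) is assumed, $b$ is scaled so that $b(1)=1$, and $C$ is a constant that may change from line to line.

## 3. The first step

*The size of $D_m$.* Put $\psi_m=\psi(2^m)$ for $m\ge0$ and $\psi_{-1}=0$. Since $L(2n)\le L(n)+1$, we have $1\le\psi_m\le\psi_{m+1}\le\psi_m+1$ for $m\ge0$. For a sequence $x=(x_m)_{m\ge0}$ decreasing to $0$, define
$$|x|_\psi^2=\sum_m\psi_m(x_m^2-x_{m+1}^2)=\sum_m(\psi_m-\psi_{m-1})x_m^2.$$
The second expression shows that $|\cdot|_\psi$ is monotone and subadditive. The first shows that
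$$|(x_{(m-j)\vee0})_m|_\psi^2\le(1+j)|x|_\psi^2,\qquad j\ge0,\tag{7}$$
and that (3) is equivalent to $|(\tau(2^m))_m|_\psi<\infty$.

**LEMMA 1.** *The numbers $\alpha_m=(\sum_{k\ge m}a_k^p)^{1/p}$ are finite. If (3) holds, then $|\alpha|_\psi<\infty$.*

PROOF. Let $N=2^k\ge4$. Since $r(N)=\|QV_Ng\|$, we have $a_k\le[r(N)+2\|g\|]/\sqrt N$. Averaging the inequality $r(N)\le r(j)+r(N-j)$ over $N/4\le j\le3N/4$ gives
$$\Big(\frac{r(N)}{\sqrt N}\Big)^p\le C\sum_{N/4\le j\le3N/4}\frac1j\Big(\frac{r(j)}{\sqrt j}\Big)^p.$$
Hence $\alpha_m\le C\tau(2^{m-2})+C2^{-m/2}\|g\|$ for $m\ge2$. Now use (7). □

**PROPOSITION 1.** *The series $D_m$ converges in $L^2(\pi_1)$, with $\|d_k\|\le a_k$ and $\|D_m\|\le3\alpha_m$. Moreover, (1) holds with $M_n=S_n(D_0)$.*

PROOF. For any $u\in L^2(\pi)$,
$$\|u(W_1)-Qu(W_0)\|^2=\|u\|^2-\|Qu\|^2\le2\langle u,(I-Q)u\rangle.$$
Also $\|u_k\|\le2^{k/2-1}a_k$, and $\|(I-Q)u_l\|\le2^{-l/2}a_l$ by (4). Thus
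$$2|\langle u_k,(I-Q)u_l\rangle|\le2^{(k-l)/2}a_ka_l.$$
Taking $k=l$ gives $\|d_k\|\le a_k$, which suffices when $p=1$. When $p=2$, the left side is symmetric in $k$ and $l$, and so
$$\Big\|\sum_{k=m}^Kd_k\Big\|^2\le\sum_{k,l=m}^K2^{-|k-l|/2}a_ka_l\le6\sum_{k=m}^Ka_k^2.$$

Finally, $\|h_m\|=o(2^{m/2})$ because $a_k\to0$, and $\|S_n(\omega_m)\|\le\sqrt n\|D_m\|+n\|g_m\|$. Choosing $m$ with $n\le2^m<2n$ in (6) gives $\|R_n\|=o(\sqrt n)$. □

*The size of $H_m$.* Call a sequence of nonnegative random variables $Y_m$ *small* if, for some $C$,
$$\sum_mP[Y_m>\lambda]\le C\lambda^{-2}\qquad\text{for all }\lambda>0.$$
A small sequence tends to $0$ w.p. 1, and a finite sum of small sequences is small. A sequence with $\sum\|Y_m\|^2<\infty$ is small. So is $2^{-m/2}\max_{0\le t\le2^m}|\xi|\circ\theta^t$ for any $\xi\in L^2(P)$, since
$$\sum_m2^{m+1}P[\xi^2>\lambda^22^m]\le4\|\xi\|^2/\lambda^2.$$
As $\bar g\in L^2(\pi)$ and $\sum a_m^2<\infty$, it follows that $G_m$ is small.

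We also need the triangle inequality in weak $L^2$. If $Y_k\ge0$ and $P[Y_k>\lambda]\le s_k^2/\lambda^2$ for all $k$ and $\lambda$, then
$$P\Big[\sum_kY_k>\lambda\Big]\le\frac4{\lambda^2}\Big(\sum_ks_k\Big)^2.\tag{8}$$
Indeed, $E[Y_k;B]\le2s_k\sqrt{P(B)}$ for every event $B$, and we may take for $B$ the event in (8).

**PROPOSITION 2.** *If $p=1$, then $H_m\to0$ w.p. 1.*

PROOF. The argument is close to one in [10]. For $0\le t\le2^k$,
$$|u_k(W_t)|\le\frac12E\Big[\sum_{0\le s<2^{k+1}}|g_k(W_s)|\,\Big|\,\mathcal F_t\Big].$$
By Doob's inequality, $Y_k=2^{-k/2}\max_{0\le t\le2^k}|u_k(W_t)|$ has $\|Y_k\|\le2a_k$. For $m>k$, cutting $[0,2^m]$ into blocks of length $2^k$ gives
$$2^{-m/2}\max_{0\le t\le2^m}|u_k(W_t)|\le Y_k^*:=\sup_N\Big[\frac1N\sum_{j=0}^{N-1}Y_k^2\circ\theta^{j2^k}\Big]^{1/2}.$$
The maximal ergodic theorem gives $P[Y_k^*>\lambda]\le4a_k^2/\lambda^2$, so $\sum Y_k^*<\infty$ w.p. 1 by (8). For each fixed $k$, the left side of the last display tends to $0$ w.p. 1. Dominated convergence in $k$ finishes the proof. □

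The next proof is modeled on the duality proof of the strong capacitary inequality of Maz'ya and Hansson; see [1], Chapter 7.

**PROPOSITION 3.** *If $p=2$, then $H_m$ is small.*

PROOF. Let $f_k=2^{k/2}|g_k|$ and $U_m=\sum_{k<m}2^{k/2}A_kf_k$. Then $\|f_k\|=a_k$ and $\sum_{k<m}|u_k|\le U_m$. Fix $\lambda>0$, and put
$$T_m=\min\{t\ge0:U_m(W_t)>\lambda2^{m/2}\},\qquad q_m=P[T_m\le2^m].$$
Thus $P[H_m>\lambda]\le q_m$. The measure $P[T_m\le2^m,\,W_{T_m}\in\cdot\,]$ is at most $(2^m+1)\pi$. Let $\nu_m$ be its density with respect to $\pi$.

For bounded $f\ge0$, self-adjointness and the strong Markov property give
$$\langle V_{2^m}\nu_m,f\rangle=E\Big[\sum_{0\le s<2^m}f(W_{T_m+s});\,T_m\le2^m\Big]\le2^{m+1}\int f\,d\pi.$$
So $V_{2^m}\nu_m\le2^{m+1}$ a.e. Next,
$$\sum_{k<m}2^{k-1}A_k^2=\sum_{0\le s<2^m}\Big(1-\frac{s+1}{2^m}\Big)Q^s,$$
because both polynomials in $Q$ become $I-A_m$ on multiplication by $I-Q$. Hence
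$$\sum_{k<m}2^kA_k^2\nu_m\le2V_{2^m}\nu_m\le2^{m+2}.\tag{9}$$

Now fix $N$ and put $z_k=\sum_{k<m\le N}2^{(k-m)/2}A_k\nu_m$. By the definition of $T_m$,
$$\lambda\sum_{m\le N}q_m\le\sum_{m\le N}2^{-m/2}\langle U_m,\nu_m\rangle=\sum_k\langle f_k,z_k\rangle\le\alpha_0\Big(\sum_k\|z_k\|^2\Big)^{1/2}.$$
By (9),
$$\sum_k\|z_k\|^2\le2\sum_{m\le l\le N}2^{-(m+l)/2}\Big\langle\sum_{k<m}2^kA_k^2\nu_m,\nu_l\Big\rangle\le8\sum_{m\le l\le N}2^{(m-l)/2}q_l\le28\sum_{l\le N}q_l.$$
Together these give $\sum_{m\le N}q_m\le28\alpha_0^2/\lambda^2$ for every $N$. □

## 4. The second step

Let $\mathcal M(f)=\sup_n|S_n(f)|/\sqrt{nL(n)}$. Cuny [9] bounded $\mathcal M(d)$ in weak $L^s$ for martingale differences $d$ and $s<2$. The exact test needs the endpoint $s=2$.

**PROPOSITION 4.** *There is an absolute constant $C$ such that*
$$P[\mathcal M(d)>\lambda]\le C\|d\|^2/\lambda^2$$
*for every martingale difference $d$ and $\lambda>0$. If the chain is reversible, the same bound holds for $\mathcal M(\check d)$.*

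PROOF. Let $w(x,y)=d(x,y)^2+E[d(W_0,W_1)^2|W_0=x]$. The inequality $e^{y-y^2/2}\le1+y+y^2/2$ shows that $\exp[sS_n(d)-s^2S_n(w)/2]$ is a supermartingale for every real $s$ (cf. [5]).

Let $N=2^m$, $x=2\sqrt{NL(N)}$ and $T=\min\{n:|S_n(d)|>x\}$. Consider the event
$$B_m=\Big\{\max_{n\le N}|S_n(d)|>3x,\ S_N(w)\le N\Big\}.$$
On $B_m$, the first $N$ increments are at most $\sqrt N\le x$ in modulus, so $|S_T(d)|\le2x$. There is then an $n\in(T,N]$ with
$$|S_n(d)-S_T(d)|>x,\qquad S_n(w)-S_T(w)\le N.$$
Given $\mathcal F_T$, this has probability at most $2e^{-x^2/(2N)}$, by the maximal inequality for the supermartingales with $s=\pm x/N$. Kolmogorov's inequality gives $P[T\le N]\le N\|d\|^2/x^2$. Thus
$$\sum_mP(B_m)\le\|d\|^2\sum_me^{-2L(2^m)}\le C\|d\|^2.$$

By the maximal ergodic theorem, $P[S_n(w)>n\text{ for some }n]\le2\|d\|^2$. Since $x\le4\sqrt{nL(n)}$ when $n\le N<2n$, it follows that $P[\mathcal M(d)>12]\le C\|d\|^2$. Replacing $d$ by $12d/\lambda$ proves the first assertion.

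For a reversible chain, reversing $(W_0,\ldots,W_N)$ preserves its law. It carries $S_n(\check d)$ to $S_N(d)-S_{N-n}(d)$, and $S_N(\check w)$ to $S_N(w)$. Therefore
$$P\Big[\max_{n\le N}|S_n(\check d)|>6x,\ S_N(\check w)\le N\Big]\le P(B_m),$$
and the argument ends as before. □

PROOF OF THEOREM 1. We first find random variables $Z_j$ with $P[Z_j>\lambda]\le C\alpha_j^2/\lambda^2$ and, w.p. 1,
$$|R_n|\le Z_j\sqrt{nL(n)}+3\cdot2^{m/2}(G_m+H_m)\qquad\text{for all }j\le m,\ n\le2^m.\tag{10}$$

If $p=1$, take $Z_j=\sum_{k\ge j}\mathcal M(d_k)$. The tail bound follows from Propositions 1 and 4 and (8), and (10) follows from (5) and (6).

If $p=2$, take $Z_j=\mathcal M(D_j)+\mathcal M(\check D_j)$. The tail bound follows from Propositions 1 and 4. The antisymmetry of $\omega_j$ gives a forward–backward decomposition of the kind introduced by Lyons and Zheng [18]:
$$2S_n(\omega_j)=S_n(D_j)-S_n(\check D_j)+g_j(W_n)-g_j(W_0).$$
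Then (10) follows from (6) with $j$ in place of $m$.

By Lemma 1, there is a nondecreasing positive sequence $\psi'_m$ with $\psi'_m/\psi_m\to\infty$ and $\sum\psi'_m(\alpha_m^2-\alpha_{m+1}^2)<\infty$. Let $j_i=\min\{m:\psi'_m\ge2^i\}$. Then
$$\sum_{i\ge0}P[Z_{j_i}>2^{-i/2}]\le C\sum_{i\ge0}2^i\alpha_{j_i}^2\le2C\sum_m\psi'_m(\alpha_m^2-\alpha_{m+1}^2)<\infty.$$
So, w.p. 1, $Z_{j_i}\le2^{-i/2}$ for all large $i$.

Given a large $n$, choose $m$ and $i$ with $n\le2^m<2n$ and $2^i\le\psi'_m<2^{i+1}$. Then $j_i\le m$ and $L(n)/b(n)\le\psi_m$, so (10) gives
$$\frac{|R_n|}{\sqrt{nb(n)}}\le\sqrt{\frac{2\psi_m}{\psi'_m}}+5(G_m+H_m).$$
The right side tends to $0$ w.p. 1, by Section 3. □

## 5. Invariance principles

In this section $p=2$, and (3) is not assumed. The main point is that the martingale $S_t(D_m)$, $t\le2^m$, has negligible quadratic variation along almost every path. The idea is that of Caccioppoli's inequality. The function $\omega_m$ is nearly harmonic, so along a path it is nearly orthogonal to the increments of any function of size $o(2^{m/2})$.

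We use the inequality of Burkholder, Davis and Gundy [7]. Let $\Psi$ be convex and increasing on $[0,\infty)$, with $\Psi(0)=0$ and $\Psi(2x)\le8\Psi(x)$. Then every martingale with $N_0=0$ satisfies
$$E\Psi\Big(\max_{t\le n}|N_t|\Big)\le CE\Psi([N]_n^{1/2}),\qquad[N]_n=\sum_{t=1}^n(N_t-N_{t-1})^2.\tag{11}$$

Put
$$J_m=2^{-m/2}\max_{1\le t\le2^m}|\omega_m(W_{t-1},W_t)|,\qquad K_m=G_m+H_m+J_m.$$
Since $\omega_m(x,y)=\omega_0(x,y)-h_m(y)+h_m(x)$, Proposition 3 shows that $J_m$ and $K_m$ are small. With $\Psi(x)=\int_0^x(\lambda^2\wedge1)\,d\lambda$, it follows that
$$\sum_mE\Psi(K_m)\le C\int_0^\infty\frac{\lambda^2\wedge1}{\lambda^2}\,d\lambda<\infty.\tag{12}$$

**PROPOSITION 5.** *With probability one, $e_m:=2^{-m}S_{2^m}(\omega_m^2)\to0$.*

PROOF. Fix $j$. For $m>j$, write $n=2^m$, $h=h_m-h_j$, $\tilde h=h\mathbf 1_{\{|h|\le\sqrt n\}}$, and
$$\xi_t=\omega_m(W_{t-1},W_t),\qquad B_t=n+\xi_1^2+\cdots+\xi_t^2.$$
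Define
$$\Lambda_m=\frac1{B_n}\sum_{t=1}^n\tilde h(W_{t-1})\xi_t,\qquad\Lambda'_m=\frac1{B_n}\sum_{t=1}^n\tilde h(W_t)\xi_t.$$
We claim that both tend to $0$ w.p. 1.

Consider the martingale
$$N_s=\sum_{t=1}^s\frac{\tilde h(W_{t-1})}{B_{t-1}}D_m(W_{t-1},W_t),\qquad s\le n.$$
Since $B_t\le(1+J_m^2)B_{t-1}$,
$$\sum_{t=1}^n\frac{\xi_t^2}{B_{t-1}^2}\le(1+J_m^2)\sum_{t=1}^n\Big(\frac1{B_{t-1}}-\frac1{B_t}\Big)\le\frac{1+J_m^2}n.$$
Also $D_m(W_{t-1},W_t)=\xi_t+g_m(W_{t-1})$ and $|\tilde h(W_{t-1})|\le\sqrt n(H_m\wedge1)$. Hence
$$[N]_n^{1/2}\le(H_m\wedge1)(1+J_m)+G_m\le K_m.$$
As $B_t$ is nondecreasing, summation by parts gives
$$|\Lambda_m|\le2\max_{s\le n}|N_s|+G_m.$$
By (11), (12) and Markov's inequality, $\sum_mP[|\Lambda_m|>\varepsilon]<\infty$ for every $\varepsilon>0$.

Because $\check\omega_m=-\omega_m$, reversing $(W_0,\ldots,W_n)$ leaves $B_n$ unchanged and carries $\Lambda_m$ to $-\Lambda'_m$. Thus $|\Lambda'_m|$ and $|\Lambda_m|$ have the same law. The claim follows from the Borel–Cantelli lemma.

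By (5), $\omega_j(x,y)-\omega_m(x,y)=h(y)-h(x)$. With probability one, $H_m\le1$ for all large $m$, and then $\tilde h=h$ at $W_0,\ldots,W_n$. For such $m$,
$$S_n(\omega_m\omega_j)-S_n(\omega_m^2)=\sum_{t=1}^n\xi_t[h(W_t)-h(W_{t-1})]=B_n(\Lambda'_m-\Lambda_m).$$
Now $B_n=n(1+e_m)$ and $2\omega_m\omega_j\le\omega_m^2+\omega_j^2$, so
$$e_m\le\frac{S_n(\omega_j^2)}n+2|\Lambda'_m-\Lambda_m|(1+e_m).$$
The claim and the ergodic theorem give $\limsup_me_m\le\|\omega_j\|^2$ w.p. 1. This holds for every $j$, and $\|\omega_j\|\le3\alpha_j+\|g_j\|\to0$. □

PROOF OF THEOREM 3. For the first assertion it suffices to take $n=2^m$. By (5) and (6),
$$\max_{k\le n}|R_k|\le\max_{k\le n}|S_k(D_m)|+3\sqrt n(G_m+H_m).$$
If $Y_m\to0$ w.p. 1, then $P[|Y_m|>\varepsilon|\mathcal F_0]\to0$ w.p. 1, by conditional dominated convergence. This applies to $G_m+H_m$. By Proposition 5, it also applies to $S_n(D_m^2)/n\le2e_m+2G_m^2$.

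Given $\delta>0$, let $T=n\wedge\min\{t:S_t(D_m^2)>\delta^2n\}$. Then $S_T(D_m^2)^{1/2}\le\sqrt n(\delta+K_m)$. Apply (11) to the stopped martingale, conditionally on $\mathcal F_0$ and with the identity function in place of $\Psi$. This gives
$$P\Big[\max_{k\le n}|S_k(D_m)|>\varepsilon\sqrt n\,\Big|\,\mathcal F_0\Big]\le P[S_n(D_m^2)>\delta^2n|\mathcal F_0]+\frac C\varepsilon\big(\delta+E[K_m|\mathcal F_0]\big).$$
By (12) and Jensen's inequality, $\sum_m\Psi(E[K_m|\mathcal F_0])<\infty$ w.p. 1, so $E[K_m|\mathcal F_0]\to0$ w.p. 1. Letting $m\to\infty$ and then $\delta\downarrow0$ proves the first assertion.

A martingale with stationary, ergodic, square integrable increments satisfies the invariance principle from almost every starting point; see [15]. (The conditional variance and Lindeberg conditions hold w.p. 1 by the ergodic theorem.) The first assertion transfers this from $M_n$ to $S_n$. □

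## 6. Examples

*Modulated autoregressions.* The processes in Theorem 2 are sums of independent components, each of which is occasionally switched on for a long time.

PROOF OF THEOREM 2. Finiteness of $\tau_\phi$ forces $\phi(x)/x\to0$. The linear interpolant of $\phi$ at $0,1,2,4,\ldots$ is concave, so there are $c_k\ge0$ with
$$\sum_{k\ge0}c_k2^{-k/2}\min(x,2^k)\le\phi(x),\tag{13}$$
and with equality at powers of two. Thus $2^{-m/2}\phi(2^m)=\sum_kc_k2^{-|k-m|/2}$. Moreover, $\tau_\phi(2^m)^p$ is comparable to $\sum_{l\ge m}[2^{-l/2}\phi(2^l)]^p$. Hence $\gamma_m=(\sum_{k\ge m}c_k^p)^{1/p}$ is finite and, by Minkowski's inequality,
$$\tau_\phi(2^m)\le C\sum_{j\ge0}2^{-j/2}\gamma_{(m-j)\vee0}.$$
Since (3) fails, (7) shows that $|\gamma|_\psi=\infty$. In particular, $\psi$ is unbounded.

Consider the finite sets $I_i=\{k:2^i\le\psi_k<2^{i+1}\}$, and put $\beta_i=(\sum_{k\in I_i}c_k^p)^{1/p}$. Then
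$$\infty=|\gamma|_\psi^2\le\sum_i2^{i+1}\Big(\sum_{j\ge i}\beta_j\Big)^2\le C\sum_i2^i\beta_i^2.$$
Keep only those $i\ge1$ with $\beta_i>0$. Since the last series diverges, there are $q_i\in(0,1]$ with
$$\sum_iq_i=\infty,\qquad\lambda_i:=(2^i\beta_i^2/q_i)^{1/2}\to\infty.$$
Let $k_i=\min I_i\ge1$, and choose $N_i\le2^{k_i}$ with $L(N_i)/b(N_i)\ge2^i$. Then $N_i\to\infty$.

Fix $i$. For $k\in I_i$, let $Y^k_t$ be the stationary solution of
$$Y^k_t=\rho_kY^k_{t-1}+\varepsilon^k_t,\qquad\rho_k=1-2^{-k},$$
where $(\varepsilon^k_t)_t$ is i.i.d. standard normal. If $p=1$, use the same noise for all $k\in I_i$. If $p=2$, use independent noises, which makes the vector chain reversible. Note that $\|Y^k_t\|\le2^{k/2}$.

The process $\Gamma_t=\sum_{k\in I_i}c_k\rho_kY^k_t$ has increments $\eta_t-\zeta_t$, where
$$\eta_t=\sum_{k\in I_i}c_k\rho_k\varepsilon^k_t,\qquad\zeta_t=\sum_{k\in I_i}c_k\rho_k2^{-k}Y^k_{t-1}.$$
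The $\eta_t$ are i.i.d. normal with standard deviation at least $\beta_i/2$. Since $\|\zeta_t\|\le4\beta_i/\sqrt{N_i}$, the Cauchy–Schwarz inequality gives
$$\Big\|\max_{n\le N_i}\frac{|\zeta_1+\cdots+\zeta_n|}{\sqrt n}\Big\|\le4\beta_i.$$
By Darling and Erdős [13], the partial sums $s_n$ of i.i.d. standard normals satisfy $\max_{n\le N}|s_n|/\sqrt{nL(N)}\to\sqrt2$ in probability. Therefore
$$\lim_{i\to\infty}P\Big[\max_{n\le N_i}\frac{|\Gamma_n-\Gamma_0|}{\sqrt{nb(n)}}>\frac12\,2^{i/2}\beta_i\Big]=1.\tag{14}$$

Let $v_t$ be a stationary chain, independent of the $Y^k$, equal to $q_i^{-1/2}$ with probability $q_i$ and to $0$ otherwise. At each step it is resampled with probability $\delta_i>0$ and is otherwise unchanged. This chain is reversible, and $\|v_t\|=1$. Put
$$X^i_t=v_t\sum_{k\in I_i}c_k2^{-k}Y^k_t.$$
Then $E[X^i_t|\mathcal F_0]=E[v_t|v_0]\sum_kc_k2^{-k}\rho_k^tY^k_0$, so
$$\sum_{t=0}^{n-1}\|E[X^i_t|\mathcal F_0]\|\le\sum_{k\in I_i}c_k2^{-k/2}\min(n,2^k).\tag{15}$$
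The same bound holds for the sum over $1\le t\le n$.

The remainder for $X^i$ is $R^i_n=\Theta_0-\Theta_n$, where $\Theta_n=\sum_{t\ge1}E[X^i_{n+t}|\mathcal F_n]\in L^2$. As $\delta_i\downarrow0$, dominated convergence gives $\|\Theta_n-v_n\Gamma_n\|\to0$, while $P[v_0=\cdots=v_{N_i}\ne0]\to q_i$. By (14), for all large $i$ we may fix $\delta_i$ so that
$$P\Big[\sup_n\frac{|R^i_n|}{\sqrt{nb(n)}}>\frac{\lambda_i}4\Big]\ge\frac{q_i}2.\tag{16}$$

Now take these chains independent for different $i$, and let $W_t$ be their product. It is mixing, because each factor is, and it is reversible if $p=2$. By (13) and (15), $X_t=\sum_iX^i_t$ converges in $L^2$ and $r(n)\le\phi(n)$. By (15) again, the quantity $\alpha_0$ for the process $\sum_{i\ge l}X^i$ is at most $C\gamma_{k_l}$, which tends to $0$. Proposition 1 then shows that $R_n=\sum_iR^i_n$ in $L^2$, and hence w.p. 1 by independence.

The sequences $R^i$ are independent and symmetric. Apply Lévy's inequality for the largest summand ([17], Proposition 2.3), first to finitely many $n$, to get
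$$P\Big[\sup_i\sup_n\frac{|R^i_n|}{\sqrt{nb(n)}}>\lambda\Big]\le2P\Big[\sup_n\frac{|R_n|}{\sqrt{nb(n)}}>\lambda\Big].$$
By (16) and the second Borel–Cantelli lemma, the left side is $1$ for every $\lambda$. So $R_n/\sqrt{nb(n)}$ is unbounded with probability at least $1/2$. Each $R^i_n$ is $o(\sqrt n)$ w.p. 1, so this is a tail event for the components. Its probability is therefore $1$. □

*Random conductances.* Let $\kappa=(\kappa_{xy})$ be positive weights on the undirected nearest-neighbor edges of $\mathbb Z^d$, with a law $\mathbb P$ that is stationary and ergodic under translations. Given $\kappa$, let $Z_n$ be the walk from $0$ that steps from $x$ to $y$ with probability $\kappa_{xy}/\sum_z\kappa_{xz}$.

**COROLLARY 2.** *If $\mathbb E\kappa_e<\infty$ for every edge $e$, then for $\mathbb P$-almost every $\kappa$, the process $Z_{\lfloor nt\rfloor}/\sqrt n$ converges in distribution to a Brownian motion with a deterministic covariance. The covariance is nondegenerate if also $\mathbb E\kappa_e^{-1}<\infty$ for every $e$.*

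PROOF. Let $W_n$ be the environment seen from $Z_n$. This chain is reversible and ergodic for $\pi(d\kappa)\propto(\sum_z\kappa_{0z})\mathbb P(d\kappa)$, and $(W_0,W_1,Z_1)$ has the same law as $(W_1,W_0,-Z_1)$; see [6], Section 2.

Let $g$ be a coordinate of the local drift $E[Z_1|W_0=\cdot\,]$. By the symmetry just stated and $|Z_1|=1$,
$$\langle g,f\rangle^2\le\tfrac14\|f(W_1)-f(W_0)\|^2=\tfrac12\langle f,(I-Q)f\rangle.$$
Taking $f=1$ shows that $g$ is centered. Taking $f=[(1+\varepsilon)I-Q]^{-1}g$ and letting $\varepsilon\downarrow0$ gives $\int(1-x)^{-1}\mu(dx)\le1/2$. So Theorem 3 applies to each coordinate of the drift.

The walk minus its accumulated drift is a martingale. Hence $Z_n$ is the sum of a bounded term, a vector of remainders covered by Theorem 3, and a martingale with stationary, ergodic, square integrable increments. As in Section 5, the martingale satisfies the invariance principle for $\pi$-almost every $\kappa$, and so does $Z_n$. The measures $\pi$ and $\mathbb P$ are equivalent. The covariance is that of the annealed limit, which is nondegenerate when $\mathbb E\kappa_e^{-1}<\infty$ [6, 14]. □

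REMARK. Under these first moment conditions the result was known for $d\le2$; see [6]. For $d\ge3$, Andres, Deuschel and Slowik [2] assumed $\kappa_e\in L^s$ and $\kappa_e^{-1}\in L^q$ with $1/s+1/q<2/d$. Bella and Schäffner [4] relaxed this to $1/s+1/q<2/(d-1)$.
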